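\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Lemma}[Teo]{Lemma}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Oss}[Teo]{Observation}
\newtheorem{Notation}[Teo]{Notation}
\theoremstyle{definition}
\newtheorem{EG}[Teo]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\MW}{\operatorname{MW}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{Mordell--Weil ranks of abelian fibered Calabi--Yau varieties}
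\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Mordell--Weil group of a Calabi--Yau variety fibered in abelian varieties of dimension $g$. We show that its rank is at most $36g(g^2+17g+1)$, whatever the dimension of the total space, the type of the polarization and the singular fibers. We also show that a fiber, together with the values of the sections on it, depends on at most $g^2+17g$ parameters. The same holds for rationally connected varieties. The bound on the rank extends to klt varieties with nef anticanonical class, with a correction given by the augmented irregularity.
\end{abstract}
\maketitle

\section{Introduction}
The group of sections is one of the basic invariants of an elliptic surface, and it makes sense for any \emph{abelian fibration}. By this we mean a dominant rational map $f:X\dashrightarrow S$ whose generic fiber is birational to a torsor under an abelian variety $A$ over $\C(S)$. The Mordell--Weil group $\MW(f)$ is the group of rational points of $A$, modulo the constant ones (see Subsection \ref{sub:MW}). It is finitely generated. In this paper we ask how large its rank can be when $X$ is a Calabi--Yau variety.

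For elliptic K3 surfaces the maximum is $18$, see \cite{Cox}. In higher dimension the question has been studied mostly for elliptic fibrations, where the rank counts the abelian gauge factors of the associated F-theory model. Lee and Weigand \cite{LW} obtain bounds for threefolds from physical arguments. Grassi, Miranda, Paranjape, Srinivas and Weigand \cite{GMPSW} prove explicit bounds for threefolds and, under additional hypotheses, for fourfolds. They raise the problem of bounding the rank in every dimension, and the bound they propose grows with $\dim X$. For fibers of higher dimension, Oguiso \cite{Og} expresses the rank, under some hypotheses on the fibration, in terms of the Picard number of $X$. Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} prove that abelian fibered irreducible Calabi--Yau varieties of a \emph{fixed} dimension are birationally bounded.

We show that there is an explicit bound for every relative dimension, and that it does not involve $\dim X$. Recall that the augmented irregularity $\widetilde q(X)$ is the supremum of $h^1(X',\mathcal O_{X'})$ over the finite covers $X'\to X$ which are \'etale in codimension one. It vanishes for simply connected manifolds. Our main result is the following (see Section \ref{sec:proof}):

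\begin{Teo}\label{teo:main}
Let $X$ be a projective variety, and let $f:X\dashrightarrow S$ be an abelian fibration of relative dimension $g$.
\begin{enumerate}
\item If $X$ is klt and $-K_X$ is nef, then
$$\rk\MW(f)\le 36g(g^2+17g+1)+2g\,\widetilde q(X).$$
\item If $X$ is rationally connected, then $\rk\MW(f)\le 36g(g^2+17g+1)$.
\end{enumerate}
\end{Teo}

In particular, on simply connected Calabi--Yau manifolds of all dimensions, the rank is bounded in terms of $g$ alone. We do not assume that $f$ has a section, that it is flat, or that $S$ is smooth. The term with $\widetilde q(X)$ cannot be removed, and the first term has to be at least $18g$ (Examples \ref{ex:kummer} and \ref{ex:k3}). We do not know the optimal order of growth in $g$. For elliptic fibrations of small dimension, the bounds of \cite{GMPSW} are better than ours.

The dimension of $X$ disappears because the fibration and its sections can only vary in a bounded number of directions.

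\begin{Teo}\label{teo:moduli}
Let $f$ be as in Theorem \ref{teo:main}, and in case (1) assume that $\widetilde q(X)=0$. Fix a polarization of $A$, and any number of points $P_1,\dots,P_r\in A(\C(S))$. Then the image of the moduli map
$$s\longmapsto (A_s,P_1(s),\dots,P_r(s))$$
has dimension at most $g^2+17g$.
\end{Teo}

Let us describe the strategy. We may assume that $A$ is simple, and we replace $S$ by a smooth model $Z$ of the image of the moduli map. Let $m$ be its dimension, and let $\Delta\subseteq Z$ be the divisor of bad reduction. We introduce a $\Q$-divisor $\Lambda$, which is the Hodge class plus a contribution from the fibers that are not semistable. On the image of a suitable curve of $X$, we prove the three inequalities
\begin{equation}\label{eq:three}
\Delta\le 18\Lambda,\qquad K_Z+\Lambda\le 0,\qquad \frac{m-g^2}{g}\,\Lambda\le K_Z+\Delta .
\end{equation}
The third one is the main point. It says that every direction in which the sections move on a fixed fiber makes $K_Z+\Delta$ more positive. When $g>1$, one has to rule out that the sections only move along a part of the Hodge bundle with little or no positivity. We do so using Ax's theorem on the exponential map \cite{Ax}.

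The inequalities \eqref{eq:three} bound $m$. We then degenerate the curve until it has many rational tails, and we show that the abelian fibration over one of the tails has few singular fibers. The rank is bounded on that tail. The degeneration is Mori's bend and break \cite{Mori}, with the idea of Jovanovic, Lehmann and Riedl \cite{JLR} of breaking the curve at all the marked points at once. The singular fibers of the limit are controlled by purity, much as in the theory of twisted stable maps \cite{AV}.

The paper is organized as follows. In Section \ref{sec:background} we collect the results we use on abelian fibrations. In Section \ref{sec:disc} we prove the first two inequalities in \eqref{eq:three}, and in Section \ref{sec:dim} the third one. In Section \ref{sec:curves} we produce rational curves with few singular fibers. Section \ref{sec:proof} contains the proofs of the two theorems, and the examples.

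All varieties are over $\C$, except in the proof of Proposition \ref{prop:bb}.

\section{Background on abelian fibrations}\label{sec:background}
This section has three parts. The first one concerns Mordell--Weil groups, and the second one the Hodge bundle near the singular fibers. In the last one we recall two results about curves which move in a variety.

\subsection{Mordell--Weil groups}\label{sub:MW}
Let $K$ be the function field of a complex variety, and let $A$ be an abelian variety over $K$. The \emph{trace} of $A$ is its largest abelian subvariety of the form $A_0\times_\C K$. We set $\MW(A):=A(K)/A_0(\C)$. This group is finitely generated by the Lang--N\'eron theorem. Its rank is invariant under isogeny, and additive on products. ``Simple'' will always mean simple over $K$.

We use the following consequence of the Grothendieck--Ogg--Shafarevich formula.

\begin{Teo}[\cite{Ray}]\label{teo:OS}
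Let $A$ be an abelian variety of dimension $g$ over $\C(\PP^1)$, whose local monodromy is trivial outside a set of $n+2$ points, with $n\ge0$. Then $\rk\MW(A)\le 2gn$.
\end{Teo}

Let $\cM$ be the moduli stack of abelian varieties of dimension $g$, with a polarization of a given degree and $r$ marked points. It is a separated Deligne--Mumford stack of finite type.

\begin{Def}\label{def:datum}
A \underline{classifying family} $(Z,\Delta,\cA,P_1,\dots,P_r)$ consists of a smooth projective variety $Z$, a reduced simple normal crossing divisor $\Delta$, a polarized abelian scheme $\cA\to Z\smallsetminus\Delta$, and sections $P_i$ of it, such that:
\begin{itemize}
\item the generic fiber $A$ is simple;
\item the monodromy around each component of $\Delta$ is not trivial, and
\item the induced map $Z\dashrightarrow\cM$ is birational onto its image.
\end{itemize}
We always denote by $m$ the dimension of $Z$, and by $g$ that of $A$.
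\end{Def}

\begin{Oss}\label{oss:descent}
Let $A$ be a simple polarized abelian variety over $K$, and let $P_1,\dots,P_r\in A(K)$ with $P_1$ of infinite order. Then these data are pulled back from a classifying family, through an inclusion $\C(Z)\subseteq K$.
\end{Oss}
\begin{proof}
Since $A$ is simple, the multiples of $P_1$ are Zariski dense. So our $K$-point of $\cM$ has no automorphisms, and it lies in the open substack where $\cM$ is an algebraic space. The data then descend to the residue field of its image. Choose a smooth projective model $Z$ of this field such that $A$ has good reduction outside a simple normal crossing divisor. The abelian scheme extends across the components with trivial monodromy \cite{Gro}, and we discard them. Rational sections of an abelian scheme over a smooth variety are regular.
\end{proof}

We will also need the Ax--Schanuel theorem for abelian varieties.

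\begin{Teo}[\cite{Ax}]\label{teo:ax}
Let $B$ be a complex abelian variety, and let $U\subseteq\Lie B$ be a germ of complex submanifold. Assume that $\exp(U)$ is not contained in a translate of a proper abelian subvariety. Then the Zariski closures of $U$ and $\exp(U)$ satisfy
$$\dim\overline U+\dim\overline{\exp(U)}\ge\dim U+\dim B.$$
\end{Teo}

\subsection{The Hodge bundle}\label{sub:hodge}
Fix a classifying family. By Kawamata's covering lemma, there is a finite Galois cover $\pi:Z'\to Z$, with group $G$, such that $Z'$ is smooth, $\pi^{-1}(\Delta)$ has normal crossings, and the local monodromies on $Z'$ are unipotent. The bundle of invariant $1$-forms then has a canonical extension $\cE$ to $Z'$. We use the following standard facts, see \cite{Kaw} and \cite{FC}.
\begin{itemize}
\item The vector bundle $\cE$ is nef.
\item It is a subbundle of the canonical extension of the first de Rham cohomology, with quotient $\cE^\vee$. On that extension, the Gauss--Manin connection $\nabla$ has logarithmic poles.
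\item Canonical extensions with unipotent monodromy commute with pull-back. Along a divisor, $\cE^\vee$ is the Lie algebra of the semiabelian model of $A$.
\end{itemize}
By a \emph{semistable frame} we mean a local frame of the canonical extension of $\Lie\cA$, on any local branched cover where the monodromy is unipotent.

Let $\omega$ be a nonzero invariant $g$-form on $A$. Its divisor as a rational section of $\det\cE$ is $G$-invariant, so it equals $\pi^*\lambda$ for a nef $\Q$-divisor $\lambda$ on $Z$. We also consider the vector bundle
$$\cL:=(\pi_*\cE^\vee)^G,$$
which extends $\Lie\cA$ to $Z$. The endomorphisms of $A$ act on $\cL$.

Let $D=\{t=0\}$ be a component of $\Delta$, near a smooth point of $\Delta$. Adjoin a root of $t$, and choose a semistable frame $e_1,\dots,e_g$ of eigenvectors for the covering group. Then $\cL$ has a frame
\begin{equation}\label{eq:frame}
t^{\alpha_1}e_1,\dots,t^{\alpha_g}e_g,\qquad \alpha_i\in[0,1)\cap\Q,
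\end{equation}
and the eigenvalues of the monodromy around $D$ are the numbers $\exp(\pm2\pi \sqrt{-1}\,\alpha_i)$.

\begin{Notation}
We set $a_D:=\sum\alpha_i$, $b_D:=\min(a_D,\frac12)$, and
$$\Lambda:=\lambda+\sum_D b_DD.$$
\end{Notation}
From \eqref{eq:frame} we get
\begin{equation}\label{eq:c1}
-c_1(\cL)=\lambda+\sum a_DD=\Lambda+(\text{an effective $\Q$-divisor}).
\end{equation}

\begin{Oss}\label{oss:sixth}
If the monodromy around $D$ is not unipotent, then $b_D\ge\frac16$.
\end{Oss}
\begin{proof}
The monodromy is an integral matrix, so for some $N\ge2$ all the primitive $N$-th roots of unity are eigenvalues. It suffices to find $a$ prime to $N$ with $\frac16\le\frac aN\le\frac12$, since then some $\alpha_i$ equals $\frac aN$ or $1-\frac aN$. Take $a=1$ if $N=2$, $a=\frac{N-1}2$ if $N$ is odd, $a=\frac N2-1$ if $4\mid N$, and $a=\frac N2-2$ otherwise.
\end{proof}

\begin{Lemma}\label{lemma:log}
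Let $\psi:V\to Z$ be a dominant morphism from a smooth variety, let $W\subseteq V$ be a prime divisor, and let $Q\in A(\C(V))$. Near a general point of $W=\{s=0\}$, a positive multiple of $Q$ can be written as $\exp(\zeta)$, where $\zeta$ is a single valued section of $\psi^*\Lie\cA$ over $\{s\ne0\}$. The coordinates of $\zeta$ in a semistable frame are holomorphic after adjoining a root of $s$. If $\ord_W\psi^*\Delta\le1$, then $\zeta$ is a holomorphic section of $\psi^*\cL$.
\end{Lemma}
\begin{proof}
Adjoin a root of $s$ so that $A$ becomes semistable, and let $\mu$ be the covering group. The component group of the N\'eron model is finite. So a multiple of $Q$ extends to a $\mu$-equivariant section of the semiabelian model. Its value at the given point lies in the subgroup fixed by $\mu$, which has finitely many components. After taking a further multiple, this value is the exponential of a $\mu$-invariant vector. The relative exponential map is a local isomorphism, so this vector extends uniquely to a holomorphic logarithm $\zeta$ of the section. By uniqueness $\zeta$ is $\mu$-invariant. The last assertion follows from \eqref{eq:frame}.
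\end{proof}

\subsection{Moving curves}\label{sub:moving}
A \emph{moving curve} on $Z$ is a general member $C\to Z$ of an irreducible family of maps from smooth projective curves which dominates $Z$. It has non-negative degree on every effective divisor. We write $\deg\cG:=c_1(\cG).C$ for a coherent sheaf $\cG$ on $Z$. Torsion free sheaves on $Z$ have a Harder--Narasimhan filtration with respect to this degree \cite{GKP}. It is preserved by every endomorphism of the sheaf.

\begin{Oss}\label{oss:neg}
Let $\cG$ be a torsion free sheaf on $Z$. Assume that, away from a subset of codimension two, $\pi^*\cG$ embeds in a tensor power $\mathcal T$ of $\cE^\vee$. Then $\deg\cG\le0$.
\end{Oss}
\begin{proof}
We get a nonzero map $\pi^*\det\cG\to\bigwedge^{\rk\cG}\mathcal T$, defined on all of $Z'$. It is not zero on a curve lying over a general $C$, and its target has nef dual.
\end{proof}

The hypothesis on $X$ will be used through the next statement.

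\begin{Teo}\label{teo:curves}
Let $X$ be either a $\Q$-factorial klt projective variety with $-K_X$ nef, or a smooth projective rationally connected variety. Let $X^\circ$ be a smooth open subset whose complement has codimension at least two. Then there is an irreducible family of smooth projective curves $C\to X^\circ$, joining two general points of $X$, such that $T_X|_C$ is nef. In the first case they are complete intersections of very ample divisors. In the second case they are rational.
\end{Teo}
The first case is Ou's generic nefness theorem \cite{Ou}, together with the Mehta--Ramanathan restriction theorem. In the second case one takes very free rational curves \cite[II.3 and IV.3]{Kol}.

\section{The discriminant and the canonical class}\label{sec:disc}
In this section we fix a classifying family, and we compare $\Lambda$ first with $\Delta$ and then with $K_Z$.

\subsection{Bounding the discriminant}
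The next lemma is a function field version of the known lower bounds for the Faltings height in terms of the degenerate fibers, see \cite{dJS}. We include the argument with theta constants, since we need to keep track of the orders of contact with $\Delta$.

\begin{Lemma}\label{lemma:disc}
For every moving curve $C$ on $Z$ we have $\Delta.C\le18\,\Lambda.C$.
\end{Lemma}
\begin{proof}
Let $\Delta_u$ be the union of the components of $\Delta$ with unipotent monodromy. By Observation \ref{oss:sixth}, it suffices to show that $\Delta_u.C\le18\,\lambda.C$. We may replace $C$ by a finite cover mapping to $Z'$. By Zarhin's trick, $B:=(\cA\times\cA^\vee)^4$ has a principal polarization. Its Hodge class is $8\lambda$.

Let $H$ be the first integral homology group of a fiber of $B$. For a positive semidefinite quadratic form $Q$ on $H_{\mathbb R}$, set
$$I(Q):=\int_{H_{\mathbb R}/H}\ \min_{h\in H}Q(x+h)\,dx,$$
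where the torus has volume one. Clearly $I(Q+Q')\ge I(Q)+I(Q')$. Assume that $Q$ comes from an integral bilinear form of rank $n\ge1$. Then $I(Q)$ is the mean of the squared norm on the Voronoi cell of a lattice of rank $n$ and covolume at least $1$. It is therefore at least the corresponding mean on a ball of volume $1$:
\begin{equation}\label{eq:ball}
I(Q)\ge\frac n{n+2}\cdot\frac{\Gamma(\frac n2+1)^{2/n}}{\pi}\ge\frac n{2\pi e}>\frac n{18}.
\end{equation}
Here we used $\Gamma(x+1)\ge((x+1)/e)^x$.

Let $p\in C$ be a point over $\Delta$, with local coordinate $w$. The logarithm of the monodromy around $p$, together with the polarization, defines a positive semidefinite form $Q_p$. We have
$$Q_p=\sum_D\ord_p(D)\,Q_D,$$
where $Q_D$ is the positive semidefinite form given by the unipotent part of the monodromy around $D$. If $D\subseteq\Delta_u$, then $Q_D$ is integral of rank at least $8$. So \eqref{eq:ball} gives
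\begin{equation}\label{eq:local}
\sum_pI(Q_p)\ge\tfrac8{18}\,\Delta_u.C.
\end{equation}

For $N$ even, consider the theta constants $\theta_x$ of $B$ with characteristics $x\in\frac1NH/H$. They are modular forms of weight $\frac12$, which the symplectic group permutes up to roots of unity. Let $\Sigma_N$ be the set of those that do not vanish identically along $C$. For $M$ divisible enough, $\prod_{\Sigma_N}\theta_x^{2M}$ is a nonzero section of the $M|\Sigma_N|$-th power of the Hodge line bundle of $B$ on $C$.

Near $p$, in a suitable symplectic basis, the period matrix is $\frac{\log w}{2\pi\sqrt{-1}}Q_p$ plus a holomorphic matrix. The series defining $\theta_x$ then shows that it vanishes at $p$ to order at least $\frac12\min_hQ_p(x+h)$. Now let $N\to\infty$. The $N$-torsion points equidistribute, and the theta divisor of a fiber is closed of measure zero, so the proportion of characteristics outside $\Sigma_N$ tends to zero. Comparing the degree of our section with its zeros, we obtain
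$$8\,\lambda.C\ge\sum_pI(Q_p).$$
We conclude by \eqref{eq:local}.
\end{proof}

\subsection{Pulling back volume forms}
The following lemma plays the role of the canonical bundle formula. It needs no minimal model of $\cA$.

\begin{Lemma}\label{lemma:K}
Let $V$ be a smooth variety with a dominant rational map $V\dashrightarrow\cA$, such that the induced map $\psi:V\to Z$ is a morphism. Let $C\to V$ be a general member of a dominating family of projective curves, which avoids any given subset of codimension two. If $T_V|_C$ is nef, then $(K_Z+\Lambda).C\le0$.
\end{Lemma}
\begin{proof}
The pull-backs of the rational volume forms of $\cA$ span a saturated rank one subsheaf $\cN\subseteq\Omega_V^{m+g}$. Since $T_V|_C$ is nef, we have $\cN.C\le0$. It is then enough to show that $\cN-\psi^*(K_Z+\Lambda)$ is $\Q$-linearly equivalent to an effective divisor.

Let $Q\in A(\C(V))$ be the point given by $V\dashrightarrow\cA$. We work near a general point of a prime divisor $W=\{s=0\}$. Let $z_1,\dots,z_g$ be the coordinates, in a semistable frame, of the logarithm $\zeta$ of Lemma \ref{lemma:log}. Let $\sigma$ be a local generator of $\omega_Z$. Up to a nonzero constant, the corresponding local generator of $\psi^*(K_Z+\lambda)$ maps to the (multivalued) form
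$$\eta:=\psi^*\sigma\wedge dz_1\wedge\dots\wedge dz_g.$$
We need to show that $\ord_W\eta\ge\ord_W\psi^*(\sum b_DD)$. Let $n:=\ord_W\psi^*\Delta$.

If $n=0$, then $\eta$ is holomorphic and there is nothing to prove.

If $n=1$, then $W$ maps to a single component $D=\{t=0\}$ of $\Delta$. Using the frame \eqref{eq:frame}, we have $z_i=t^{\alpha_i}h_i$ with $h_i$ holomorphic. Since $\sigma\wedge dt=0$, we get $\eta=t^{a_D}\psi^*\sigma\wedge dh_1\wedge\dots\wedge dh_g$. So $\ord_W\eta\ge a_D\ge b_D$.

If $n\ge2$, then $\psi^*\sigma$ is $s^n$ times a form with logarithmic poles along $W$. The $dz_i$ have bounded coefficients in a logarithmic frame. Therefore $\ord_W\eta\ge n-1\ge\frac n2$, which suffices since $b_D\le\frac12$.
\end{proof}

\section{The dimension of a classifying family}\label{sec:dim}
The goal of this section is the following inequality.

\begin{Prop}\label{prop:dim}
For every classifying family, and every moving curve $C$ on $Z$,
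$$(K_Z+\Delta).C\ \ge\ \frac{m-g^2}{g}\,\Lambda.C.$$
\end{Prop}

We first differentiate the sections along the directions in which $\cA$ is constant. Then we show that these derivatives are well distributed with respect to the Harder--Narasimhan filtration of $\cL$.

\subsection{Differentiating the sections}
Let $\cF\subseteq T_Z(-\log\Delta)$ be the saturated subsheaf which is generically the kernel of the Kodaira--Spencer map of $\cA$. The connection $\nabla$ has logarithmic poles. So, in codimension one, the Kodaira--Spencer map embeds $\pi^*(T_Z(-\log\Delta)/\cF)$ in $\cE^\vee\otimes\cE^\vee$. By Observation \ref{oss:neg},
\begin{equation}\label{eq:F}
-(K_Z+\Delta).C\le\deg\cF.
\end{equation}

If $v$ is a local section of $\cF$, then $\nabla_v$ preserves the Hodge filtration. It thus acts on $\Lie\cA$, and it kills the period lattice. Hence
$$\delta(v):=(\nabla_v\log P_1,\dots,\nabla_v\log P_r)$$
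does not depend on the choice of the logarithms. On a submanifold along which $\cA$ is constant with fiber $A_z$, it is the differential of the map $P:=(P_1,\dots,P_r)$ to $A_z^r$.

\begin{Lemma}\label{lemma:delta}
The map $\delta$ extends to an injective morphism of sheaves $\cF\to\cL^{\oplus r}$ on $Z$.
\end{Lemma}
\begin{proof}
By Hartogs' theorem and GAGA, it suffices to extend it at a general point of a component $D=\{t=0\}$ of $\Delta$. By Lemma \ref{lemma:log}, a multiple of $P_i$ has a logarithm which is a holomorphic section of $\cL$. A local section $v$ of $\cF$ is tangent to $D$, so it lifts to an invariant logarithmic vector field after adjoining a root of $t$. Then $\nabla_v$ preserves the canonical extension of $\Lie\cA$, and its subsheaf of invariant sections, which is $\cL$.

Finally, $\delta$ is injective because $Z\dashrightarrow\cM$ is generically an immersion.
\end{proof}

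\subsection{The position of the derivatives}
Let $0=\cL_0\subset\cL_1\subset\dots\subset\cL_l=\cL$ be the Harder--Narasimhan filtration with respect to $C$. Let $\mu_1>\dots>\mu_l$ be its slopes. Since $\pi^*\cL\subseteq\cE^\vee$, Observation \ref{oss:neg} gives $\mu_1\le0$.

Consider the rational map which sends $z\in Z$ to the polarized abelian variety $A_z$, together with the flag $(\cL_i)_z$ in its Lie algebra. The moduli stack of such objects has dimension at most
$$\frac{g(g+1)}2+\frac{g(g-1)}2=g^2.$$

\begin{Notation}
We denote by $k$ the dimension of the general fiber of this map, so that $k\ge m-g^2$. We denote by $\cF'\subseteq\cF$ the sheaf of vector fields tangent to its fibers.
\end{Notation}

\begin{Lemma}\label{lemma:rank}
Let $c_i:=\rk(\cL/\cL_i)$. The composition $\cF'\xrightarrow{\ \delta\ }\cL^{\oplus r}\to(\cL/\cL_i)^{\oplus r}$ has rank at least $kc_i/g$.
\end{Lemma}
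\begin{proof}
Let $\rho$ be the rank of this composition, and let $\cK\subseteq\cF'$ be its kernel.

\textbf{Step 1: the abelian subvariety spanned by $\cK$.} Fix a small ball $O\subseteq Z\smallsetminus\Delta$ around a general point. Among the families of abelian subvarieties $B\subseteq\cA^r|_O$ such that $\delta(\cK)\subseteq\Lie B$, there is a smallest one, since the condition is stable under intersections. The sheaf $\delta(\cK)$ is defined on all of $Z$. So, by analytic continuation, this smallest $B$ is invariant under monodromy. It thus comes from an abelian subvariety of $A^r$ defined over $\C(Z)$.

Since $A$ is simple, there is an isogeny of $A^r$ which maps $A^n\times\{0\}$ onto $B$, for some $n$. This isogeny preserves $\cL_i^{\oplus r}$, because $\cL_i$ is preserved by the endomorphisms of $A$. Therefore, at a general point $z$,
\begin{equation}\label{eq:B}
\dim B_z=ng,\qquad \dim\big(\Lie B_z\cap(\cL_i)_z^{\oplus r}\big)=n(g-c_i).
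\end{equation}

Now take $z\in O$ very general. Then every abelian subvariety of $A_z^r$ extends to a family over $O$, and there are countably many such families. If one of them does not contain $B$, then its Lie algebra contains $\delta(\cK)$ only along a proper analytic subset of $O$. Hence $B_z$ is the smallest abelian subvariety of $A_z^r$ whose Lie algebra contains $\delta(\cK_z)$.

\textbf{Step 2: Ax's theorem.} Let $Y$ be a connected \'etale neighborhood of $z$ in its fiber, on which $\cA$ and the flag are constant. It has dimension $k$, and the sections give an algebraic map $P:Y\to A_z^r$. By Lemma \ref{lemma:delta}, it is an immersion at $z$. Let $y$ be the rank of the composition $Y\to A_z^r/B_z$, which is constant near $z$. Then
\begin{equation}\label{eq:k}
k\le y+ng.
\end{equation}

Near $z$, the map $\log P$ taken modulo $(\cL_i)_z^{\oplus r}$ has constant rank $\rho$ on $Y$. Its fiber $Y_0$ through $z$ is a germ of dimension $k-\rho$, with tangent sheaf $\cK$. Set
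$$U:=\log P(Y_0)-\log P(z).$$
By Step 1, $U$ is contained in $\Lie B_z\cap(\cL_i)_z^{\oplus r}$, and $\exp(U)$ lies in no proper abelian subvariety of $B_z$. Moreover, $Y_0$ is contained in the component through $z$ of a fiber of $Y\to A_z^r/B_z$. This component is algebraic, of dimension $k-y$. So
$$\dim\overline U\le n(g-c_i),\qquad \dim\overline{\exp(U)}\le k-y.$$
Theorem \ref{teo:ax} gives $n(g-c_i)+(k-y)\ge(k-\rho)+ng$, that is $\rho\ge y+nc_i$. Using \eqref{eq:k}, we conclude that
\[\rho\ge\frac{c_i}g(y+ng)\ge\frac{kc_i}g.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dim}]
Let $\rho_i$ be the rank of $\cF\to(\cL/\cL_i)^{\oplus r}$. By Lemma \ref{lemma:rank}, $\rho_i\ge kc_i/g$. Filter $\cF$ by the preimages of the $\cL_i^{\oplus r}$. The $i$-th graded piece has rank $\rho_{i-1}-\rho_i$, and it embeds in a semistable sheaf of slope $\mu_i$. Setting $\mu_0:=0$, all the differences $\mu_{i+1}-\mu_i$ are non-positive, so
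$$\deg\cF\le\sum_{i=1}^l(\rho_{i-1}-\rho_i)\mu_i=\sum_{i=0}^{l-1}\rho_i(\mu_{i+1}-\mu_i)\le\frac kg\sum_{i=0}^{l-1}c_i(\mu_{i+1}-\mu_i)=\frac kg\deg\cL.$$
By \eqref{eq:F} and \eqref{eq:c1} we get $(K_Z+\Delta).C\ge\frac kg\Lambda.C$. Finally, $k\ge m-g^2$ and $\Lambda.C\ge0$.
\end{proof}

\section{Rational curves with few singular fibers}\label{sec:curves}
The usual bend and break estimates bound the degree of a rational curve with respect to a nef divisor. They do not apply to $\Delta$, which need not be nef. In this section we bound instead the number of points where the monodromy is not trivial.

\begin{Prop}\label{prop:bb}
Let $Z$ be a smooth projective variety of dimension $m$, let $\Delta$ be a reduced divisor, and let $\mathbb V$ be a local system of free abelian groups of finite rank on $Z\smallsetminus\Delta$. Let $\varphi:C\to Z$ be a map from a smooth projective curve, with $\varphi(C)\not\subseteq\Delta$ and $\kappa:=-K_Z.C>0$. Set
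$$n:=\left\lfloor\frac{(m+1)\,\Delta.C}{\kappa}\right\rfloor.$$
Then, for all but finitely many $c\in C$, there is a nonconstant map $u:\PP^1\to Z$ through $\varphi(c)$ such that $u^*\mathbb V$ has nontrivial local monodromy at no more than $n+2$ points.
\end{Prop}
\begin{proof}
Fix an embedding $Z\subseteq\PP^a$ with hyperplane class $H$. Choose $\epsilon>0$ such that
\begin{equation}\label{eq:eps}
\frac{(m+1)(\Delta+\epsilon H).C}{\kappa}<n+1.
\end{equation}
Let $M$ be the scheme of pairs $(u,c)$, where $u:\PP^1\to Z$ has degree between $1$ and $(n+1)/\epsilon$, and $u(0)=\varphi(c)\notin\Delta$. It is of finite type.

\textbf{Step 1: reduction to positive characteristic.} Divide $M$ into finitely many smooth connected strata, over each of which the sets $u^{-1}(\Delta)$ form a finite \'etale family. The conjugacy classes of the local monodromies of $u^*\mathbb V$ are constant along each stratum. So there is an $N$ such that those which are not trivial remain nontrivial modulo $N$. Let $\widetilde Z\to Z\smallsetminus\Delta$ be the Galois cover defined by the monodromy of $\mathbb V/N\mathbb V$. We say that $(u,c)$ is \emph{good} if $u^*\widetilde Z$ is branched over at most $n+2$ points. The good pairs form a union of strata, and we need to show that their image in $C$ is infinite.

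Spread out all these data over a finitely generated subring of $\C$ in which the degree of $\widetilde Z$ is invertible. By Abhyankar's lemma, the number of branch points is still constant along each stratum. So the image in $C$ of the good pairs is constructible, and it suffices to show that it is infinite over each geometric closed point of the base. From now on we work over $\overline{\mathbb F}_p$.

\textbf{Step 2: breaking the curve.} Let $\gamma$ be the genus of $C$. Let $\varphi_q:C_q\to Z$ be the composition of $\varphi$ with a Frobenius morphism of degree $q\gg0$. The curve $C_q$ still has genus $\gamma$. Set
$$h:=\left\lfloor\frac{q\kappa+m(1-\gamma)-\gamma}{m+1}\right\rfloor.$$
Choose distinct points $p_1,\dots,p_h\in C_q$, avoiding any given finite set, with $x_i:=\varphi_q(p_i)\notin\Delta$. We will find a good pair passing through one of the $x_i$.

The scheme of maps $C_q\to Z$ sending each $p_i$ to $x_i$ has dimension at least $q\kappa+m(1-\gamma)-hm$ at $\varphi_q$, see \cite[II.1.7]{Kol}. Fixing the pull-back $L$ of $H$ lowers the dimension by at most $\gamma$. We obtain an irreducible family of dimension at least $h$, which we view inside $\PP(H^0(L)^{a+1})$. At every point $(s_0,\dots,s_a)$ of its closure, the vector $(s_0(p_i),\dots,s_a(p_i))$ lies on the line $x_i$. So the vanishing of this vector is a single linear condition. Therefore the closure contains a point for which all the $p_i$ are base points.

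Choose a smooth pointed curve $(T,0)$ mapping to the closure, with $0$ going to this point and $T\smallsetminus\{0\}$ going to the family. It defines a rational map
$$F:C_q\times T\dashrightarrow Z,$$
given by sections with finitely many common zeros. Hence $F$ is not defined at the points $(p_i,0)$. After a finite base change and shrinking $T$, the horizontal curves which $F$ maps to $\Delta$ are sections over $T$. There are at most $q\,\Delta.C$ of them. Let $n_i$ be the number of those passing through $(p_i,0)$.

Resolve $F$ by blowing up points. The exceptional locus over $(p_i,0)$ is a tree of rational curves, and it is not contracted to a point. Its image contains $x_i$, because $F$ maps $\{p_i\}\times T$ to $x_i$. So it has a component $R_i$, of degree $d_i>0$, whose image contains $x_i$. We have $\sum n_i\le q\,\Delta.C$ and $\sum d_i\le q\,H.C$. By \eqref{eq:eps}, for $q$ large there is an $i$ such that $n_i+\epsilon d_i<n+1$. In particular $n_i\le n$ and $d_i\le(n+1)/\epsilon$.

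\textbf{Step 3: counting the branch points.} Starting from $C_q\times T$, blow up the center of the valuation $R_i$ repeatedly, until this center becomes a curve. We get a smooth surface on which $R_i$ is the last exceptional curve. The special fiber has normal crossings at each step, so $R_i$ meets the rest of it in at most two points. It meets the sections mapping to $\Delta$ in at most $n_i$ points.

Let $x$ be any other point of $R_i$. The curve $R_i$ does not map to $\Delta$, since $x_i\notin\Delta$. So no curve through $x$ maps to $\Delta$, and $F^*\widetilde Z$ is finite \'etale on a punctured neighborhood of $x$. By purity of the branch locus, it extends to a finite \'etale cover of a neighborhood of $x$. Its restriction to $R_i$ is then unbranched at $x$. Thus $R_i\to Z$ gives a good pair.
\end{proof}

\begin{Prop}\label{prop:rank}
Consider a classifying family such that $P_1,\dots,P_r$ are linearly independent over $\Z$. Let $C$ be a moving curve with $\kappa:=-K_Z.C>0$. Then
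$$r\le2g(m+1)\,\frac{\Delta.C}{\kappa}.$$
\end{Prop}
\begin{proof}
We may assume that $C$ passes through a very general point of $Z$. Apply Proposition \ref{prop:bb} to the local system given by the first homology of the fibers of $\cA$. We get a nonconstant map $u:\PP^1\to Z$ through a very general point $z$. By Theorem \ref{teo:OS}, $\rk\MW(u^*\cA)\le2gn$. It remains to show that the $P_i$ are independent in this group.

Assume that a nontrivial combination $Q$ of them restricts to a constant point of the trace of $u^*\cA$. Since $A$ is simple and $Q$ has infinite order, the multiples of $Q$ are Zariski dense in $A$. As $z$ is very general, the multiples of $Q(z)$ are Zariski dense in $A_z$. So the trace of $u^*\cA$ is all of $u^*\cA$. But maps from $\PP^1$ to an abelian variety are constant. Hence all the $P_i$ are constant along $u$, and $u$ is contracted by $Z\dashrightarrow\cM$. This is impossible, since this map is injective near $z$.
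\end{proof}

\section{Bounding the Mordell--Weil rank}\label{sec:proof}
We first treat a simple quotient of the generic fiber. Then we deduce the two theorems of the introduction, and we discuss how far they can be improved.

Let $f:X\dashrightarrow S$ be as in Theorem \ref{teo:main}, and let $K:=\C(S)$. In case (1) we replace $X$ by a small $\Q$-factorialization, which does not change $\widetilde q:=\widetilde q(X)$. In case (2) we replace $X$ by a resolution, and we set $\widetilde q:=0$.

\begin{Prop}\label{prop:simple}
Let $A$ be a simple polarized abelian variety of dimension $g$ over $K$, which is dominated by the generic fiber of $f$. Let $P_1,\dots,P_r\in A(K)$ be independent in $\MW(A)$, with $r\ge1$. Let $m$ be the dimension of the associated classifying family. Then one of the following holds:
\begin{itemize}
\item $r\le2g\widetilde q$, or
\item $m\le g^2+17g$ and $r\le36g(m+1)$.
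\end{itemize}
\end{Prop}
\begin{proof}
Let $(Z,\Delta,\cA,P_1,\dots,P_r)$ be the classifying family given by Observation \ref{oss:descent}. We have a dominant map $X\dashrightarrow\cA$. The induced map $\psi:X\dashrightarrow Z$ is a morphism on a smooth open subset $X^\circ$, whose complement has codimension at least two. Let $C\to X^\circ$ be a general curve as in Theorem \ref{teo:curves}. It is a moving curve on $Z$, and $\Lambda.C\ge0$.

\textbf{Case 1: $\Lambda.C>0$.} By Proposition \ref{prop:dim} and Lemmas \ref{lemma:disc} and \ref{lemma:K},
$$\frac{m-g^2}{g}\,\Lambda.C\le(K_Z+\Delta).C\le17\,\Lambda.C.$$
So $m\le g^2+17g$. The same two lemmas give $\kappa=-K_Z.C\ge\Lambda.C>0$ and $\Delta.C\le18\kappa$. Then $r\le36g(m+1)$ by Proposition \ref{prop:rank}.

\textbf{Case 2: $\Lambda.C=0$.} Then $\lambda.C=0$, and $\Delta.C=0$ by Lemma \ref{lemma:disc}. So $\cA$ pulls back to an abelian scheme over $C$ whose Hodge bundle has degree zero. Such an abelian scheme is isotrivial.

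If $C$ is rational, this abelian scheme and its sections are constant, so $\psi(C)$ is a point. Since our curves join two general points, $Z$ is a point. This contradicts the fact that $P_1$ is not constant.

We are then in case (1) of Theorem \ref{teo:main}, and $C$ is a complete intersection of very ample divisors. It meets every divisor, so $\psi^{-1}(\Delta)$ is empty. Hence $\psi^*\cA$ is an isotrivial polarized abelian scheme over $X^\circ$. It becomes constant, with fiber $A_0$, on a finite \'etale cover of $X^\circ$. This cover extends to a finite cover $X'\to X$ which is \'etale in codimension one. The variety $X'$ is klt, so its Albanese variety has dimension at most $\widetilde q$. The points $P_i$ define elements of $\operatorname{Hom}(\operatorname{Alb}X',A_0)$, a group of rank at most $2g\widetilde q$.

These elements are independent. Indeed, assume that a nontrivial combination $Q$ of the $P_i$ becomes constant on $X'$. Then the classifying family of $(A,Q)$ is a point. So $A$ and $Q$ are constant over $K$, contrary to our hypothesis. Therefore $r\le2g\widetilde q$.
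\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
A torsor under $A$ has finite order, so it admits a finite surjective $K$-morphism to $A$. Choose an isogeny $A\to\prod A_j$, with $A_j$ simple of dimension $g_j$. Each $A_j$ is dominated by the generic fiber of $f$. Proposition \ref{prop:simple} gives
$$\rk\MW(A_j)\le36g_j(g_j^2+17g_j+1)+2g_j\widetilde q.$$
The theorem follows by adding these inequalities, since $\sum g_j=g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:moduli}]
The dimension of the image of the moduli map does not change under isogenies of $A$. It also does not change if we replace the points by nonzero multiples, or if we add to the list constant points or linear combinations of the given ones. So it is at most $\sum m_j$, where $m_j$ is the corresponding dimension for $A_j$, marked with a maximal independent subset of $\MW(A_j)$. If this subset is empty, then $m_j\le g_j(g_j+1)/2$. Otherwise $m_j\le g_j^2+17g_j$ by Proposition \ref{prop:simple}, since $\widetilde q=0$. Therefore $\sum m_j\le g^2+17g$.
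\end{proof}

\begin{EG}\label{ex:kummer}
Let $E$ be an elliptic curve with complex multiplication. For $n\ge2$, consider the projection
$$f:X=E^n/\{\pm1\}\longrightarrow E^{n-1}/\{\pm1\}.$$
The variety $X$ has canonical singularities, $K_X\equiv0$, and $\widetilde q(X)=n$. The group $\MW(f)$ contains $\operatorname{Hom}(E^{n-1},E)$, which has rank $2n-2$. So for $g=1$ the coefficient of $\widetilde q(X)$ in Theorem \ref{teo:main} is optimal.
\end{EG}

\begin{EG}\label{ex:k3}
Let $Y\to\PP^1$ be an elliptic K3 surface of Mordell--Weil rank $18$, see \cite{Cox}. Then $Y^g$ is simply connected with trivial canonical bundle, and $Y^g\to(\PP^1)^g$ is an abelian fibration of rank $18g$. So the best possible bound in Theorem \ref{teo:main} grows at least linearly, and at most cubically, with $g$.
\end{EG}

\end{document}
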